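\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Optimal dimension dependence in the equidistribution of nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Leng's equidistribution theorem lowers the step of a nilsequence with mean at least $\delta$, on a nilmanifold of dimension $d$ and complexity $M$, at a cost of $(M/\delta)^{d^{O(1)}}$. We reduce the cost to $(d/\delta)^{O(d)}$, for periodic and for general multiparameter nilsequences. The new bound does not involve $M$, and from step three onwards it is optimal up to the constant in the exponent. For functions with $d$ bounded derivatives, the exponent of $\delta$ is independent of the dimension.
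\end{abstract}
\maketitle

\section{Introduction}
A nilsequence with nonzero vertical frequency can have a large mean only if it is, in disguise, a nilsequence of smaller step. This follows from the equidistribution theory of Green and Tao \cite{GT12}, which gives bounds doubly exponential in the dimension \cite{TT}. Leng obtained singly exponential bounds for periodic nilsequences \cite[Theorem 2]{Len1} and for general ones \cite{Len2}. In degree $k$, dimension $d$ and complexity $M$, with mean at least $\delta$, his bound is
\begin{equation}\label{leng}
(M/\delta)^{O_k(d^{O_k(1)})}.
\end{equation}
His theorem is a main input to the quasi-polynomial inverse theorem for the Gowers norms \cite{LSS}. It is used with the same bound in recent work on primes in short intervals \cite{Ter}, and we know of no better bound in the literature. In this article we find the correct order of the exponent.

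\subsection{Main results}
The terminology is recalled in Section 2. Lipschitz conditions refer to the Riemannian metric in which the Mal'cev basis is orthonormal. This is a weaker requirement than the one in \cite{Len1,Len2}.

\begin{theorem}\label{main}
For all $k,\ell\ge1$ there is $C=C(k,\ell)$ with the following property. Let $\delta\in(0,1/10)$, and let $G/\Gamma$ be a nilmanifold of step $s$, degree $k$, dimension $d$ and arbitrary complexity. Let $F$ be a $1$-Lipschitz $G_{(s)}$-vertical character with nonzero frequency $\xi$, let $g\in\mathrm{poly}(\Z^\ell,G)$, and suppose that
\[
\big|\E_{n\in[N_1]\times\dots\times[N_\ell]}F(g(n)\Gamma)\big|\ge\delta.
\]
Put $Q=(d/\delta)^{Cd}$. Then either $\min_iN_i\le Q$, or there are horizontal characters $\eta_1,\dots,\eta_r$, with $1\le r\le\dim(G/[G,G])$, such that
\[
|\eta_i|\le Q,\qquad \|\eta_i\circ g\|_{C^\infty[N]}\le Q,
\]
and
\begin{equation}\label{drop}
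\xi([[[w_1,w_2],w_3],\dots,w_s])=0\quad\text{for all }w_1,\dots,w_s\in\bigcap_{i=1}^r\ker\eta_i.
\end{equation}
\end{theorem}

The remaining factor $d$ in the exponent of $\delta$ is caused only by the low regularity of $F$. Call $F$ \emph{$m$-smooth} if it is $C^m$ and its derivatives of orders $0,\dots,m$ along the Mal'cev basis are bounded by $1$.

\begin{theorem}\label{smooth}
If $F$ is $m$-smooth for some $m\ge1$, then Theorem \ref{main} holds with
\[
Q=(2d)^{Cd}\,\delta^{-C(1+d/m)}.
\]
\end{theorem}

In the setting of \cite[Theorem 2]{Len1} we obtain the following, with no condition on the period.

\begin{corollary}\label{periodic}
Take $\ell=1$ in Theorem \ref{main} or \ref{smooth}, and suppose that $g(n)\Gamma$ is periodic modulo $N=N_1$. Then there are at most $\dim(G/[G,G])$ horizontal characters of size at most $Q$ which satisfy $\|\eta_i\circ g\|_{C^\infty[N]}=0$ and \eqref{drop}.
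\end{corollary}

These bounds cannot be improved, except in the value of $C$.

\begin{theorem}\label{sharp}
For each $s\ge3$ there is $c>0$ such that for every $d\ge1/c$ there is a nilmanifold of dimension $d$, step and degree $s$, and complexity $O_s(1)$, with the following properties.
\begin{enumerate}
\item[(i)] For each $\delta\le c$, Corollary \ref{periodic} fails for some $1$-Lipschitz $F$ and some prime $N$ if $Q$ is replaced by $(d/\delta)^{cd}$.
\item[(ii)] For each $\delta\le c$ and every sufficiently large prime $N$, it fails with $Q=\delta^{-cd}$, even for a function which is $1$-Lipschitz in the sense of \cite{Len1,Len2}.
\item[(iii)] For each $m$ and all sufficiently small $\delta$, it fails for some $m$-smooth $F$ with $Q=\delta^{-cd/m}$.
\end{enumerate}
\end{theorem}

We have not tried to optimize the dependence of $C$ on $k$ and $\ell$.

\subsection{Discussion of the proof}
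The proof of \eqref{leng} applies van der Corput's inequality, obtains a family of characters for each derivative of the nilsequence, and pigeonholes over these families. Each such step multiplies the exponent by a power of $d$. We never pigeonhole over subspaces. Our induction carries a lower bound for a correlation, and characters appear only at the end.

The commutator form in \eqref{drop} gives rise to a bracket phase $\chi_\xi(x_1,\dots,x_s)$ on $\g^s$. We repeatedly compare its values when two different arguments are multiplied by the same integer, and call the result $\D\chi_\xi$. There are then three steps.
\begin{enumerate}
\item The operator $\D$ removes all terms of lower step. Using this, we show that $\D\chi_\xi$ is biased when its arguments run over integer combinations of the Taylor coefficients of $g$.
\item In each argument separately, $\D\chi_\xi$ is essentially a horizontal character of controlled size. The bias therefore spreads to the common kernel $W$ of all such characters which are smooth along $g$.
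\item Bias on $W$ forces \eqref{drop}. This uses the Szemer\'edi--Trotter theorem, in the way introduced by Elekes \cite{Ele} for the sum-product problem.
\end{enumerate}
Our manipulation of bracket phases is a quantitative variant of the symbol calculus of Green, Tao and Ziegler \cite{GTZ}; see also \cite{LSS}. It uses the cube groups of Host and Kra \cite{HK}. Lemma \ref{rules} is an analogue of the monotonicity and subadditivity of analytic rank \cite{Lov}. Of Leng's theorem we use only the classical case $G=\R$.

\subsection{Organization of the paper}
Section 2 fixes notation. Section 3 explains the operator $\D$ in an example and proves the bracket polynomial lemma that we need. Sections 4 and 5 set up the calculus of multilinear phases. Section 6 carries out the first step above, and Section 7 carries out the other two and proves the upper bounds. Theorem \ref{sharp} is proved in Section 8. Appendix A contains the reductions which remove the complexity and smooth the function $F$.

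\section{Notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. For $N=(N_1,\dots,N_\ell)$ we put $[N]=\prod_i\{1,\dots,N_i\}$, and we use multi-index notation. As in \cite{Len1},
\[
\Big\|\sum_j\beta_jn^j\Big\|_{C^\infty[N]}=\max_{j\ne0}N^j\|\beta_j\|.
\]
This dominates the norm of \cite{Len2} up to a factor $O_{k,\ell}(1)$.

A nilmanifold of degree $k$ is as in \cite[Section 2]{Len2}. Thus $G$ is connected and simply connected, with a filtration $G=G_0=G_1\supseteq\dots\supseteq G_{k+1}=1$. The Mal'cev basis $X_1,\dots,X_d$ of $\g$ has terminal segments spanning the $\g_j$, and $\Gamma$ is the set of products $\exp(t_1X_1)\cdots\exp(t_dX_d)$ with $t_i\in\Z$. The complexity is the largest height of a structure constant. A polynomial sequence satisfies $\log g(n)=\sum_j\alpha_jn^j$ with $\alpha_j\in\g_{|j|}$.

The lower central series is $G_{(i)}$. A $G_{(s)}$-vertical character with frequency $\xi$ is a function with $F(zx)=e(\xi(z))F(x)$ for $z\in G_{(s)}$. A horizontal character is a continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subseteq\Z$, and its size is $\max_i|\eta(X_i)|$. We identify homomorphisms to $\R$ with linear functionals on the Lie algebra.

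Elements of $\g$ act as right-invariant vector fields. Let $|\cdot|_2$ be the norm for which the $X_i$ are orthonormal. We call $F$ \emph{$1$-Lipschitz} if $|F|\le1$ and $|F(\exp(X)x)-F(x)|\le|X|_2$. In the metric of \cite{Len2}, subdividing the path $\exp(tX)$ shows that $\exp X$ is within $|X|_\infty\le|X|_2$ of the identity. So a function which is $1$-Lipschitz there is $1$-Lipschitz here.

We quote two results. The first is the case $G=\R$ of the main theorem of \cite{Len2}; see also \cite{GT12}.

\begin{lemma}[Weyl]\label{weyl}
Let $P$ be a real polynomial of degree at most $k$ in $\ell$ variables with $|\E_{n\in[N]}e(P(n))|\ge\rho$, where $0<\rho<1/10$. Then either $\min_iN_i\le\rho^{-O_{k,\ell}(1)}$, or there is a positive integer $q$ with $q,\ \|qP\|_{C^\infty[N]}\le\rho^{-O_{k,\ell}(1)}$.
\end{lemma}

\begin{lemma}[Szemer\'edi--Trotter \cite{ST}]\label{st}
There are $O((ab)^{2/3}+a+b)$ incidences between $a$ points and $b$ lines in $\R^2$.
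\end{lemma}

\subsection{Parameters}
Fix $2\le s\le k$, $d\ge3$ and a real number $R\ge d$, and put
\[
V=R^d,\qquad K=\lceil V^{C_0}\rceil,\qquad E=k^2\binom s2,\qquad m_0=2^{(k+1)^2}d.
\]
Implied constants may depend on $k$, $\ell$ and the implied constants in the hypotheses at hand. \emph{They never depend on $C_0$.} Our lemmas are applied only $O(1)$ times in succession. We may therefore choose $C_0=C_0(k,\ell)$ last, so that $K$ exceeds every quantity $V^{O(1)}$ that occurs.

A vector or linear map is \emph{short} if its norm is at most $R^{O(1)}$. A group element is short if its logarithm is.

\subsection{Lie lattices}
Let $c_0=c_0(k)$ be a multiple of $k!$ and of the denominators in the Baker--Campbell--Hausdorff (BCH) formula up to degree $k$. One value works for any number of factors, since each monomial involves at most $k$ of them.

\begin{definition}
A \emph{Lie lattice} is a real Lie algebra $\h$ of step at most $s$ and dimension $O(d)$, with a Euclidean norm and a lattice $\Lambda$, such that
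\[
|[x,y]|\le R^{O(1)}|x||y|,\qquad[\Lambda,\Lambda]\subseteq c_0\Lambda,
\]
and such that $\h$ is good. Here a subspace is \emph{good} if it is spanned by short vectors of $\Lambda$.
\end{definition}

In a Lie lattice, $\exp\Lambda$ is a group and its adjoint action preserves $\Lambda$. Sums and brackets of good subspaces are good. Direct sums of $O(1)$ Lie lattices, good subalgebras, and quotients by good ideals are Lie lattices. If $U$ is good, then $\Lambda\cap U$ has a $\Z$-basis of short vectors. For $x\in U$ we write $\{x\}$ for its representative in the half-open parallelepiped on this basis.

Suppose that $\h=\h^1\supseteq\dots\supseteq\h^{k+1}=0$ are good and $[\h,\h^t]\subseteq\h^{t+1}$. Then each $x\in\exp\h$ can be written as $b\gamma$ with $b$ short and $\gamma\in\exp\Lambda$. Indeed, suppose that $\log x$ is short modulo $\h^t$, and let $v$ be its orthogonal projection to $\h^t$. Then $\log(x\exp(\{v\}-v))$ is short modulo $\h^{t+1}$, and we iterate. We call this procedure \emph{rounding}.

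Finally, $\|F\|_{C^m}$ is the supremum of $|Y_1\cdots Y_nF|$ over $0\le n\le m$ and vectors $Y_i\in\h$ of norm at most $1$.

\section{Bracket polynomial heuristics}
In step two, the model for $\chi_\xi$ is $e(\{x\}\cdot y)$ with $x,y\in\R^d$. For an integer $\lambda$,
\[
e(\{\lambda x\}\cdot y)\,\overline{e(\{x\}\cdot\lambda y)}=e\big((\{\lambda x\}-\lambda\{x\})\cdot y\big).
\]
The same operation sends a genuinely bilinear phase, which has lower step, to $1$. Moreover $\{\lambda x\}-\lambda\{x\}$ is an \emph{integer} vector with entries at most $\lambda$, so the right side is a small horizontal character in $y$. These observations lie behind the first two steps of the proof. The third step must undo the operation, and the next lemma does this.

\begin{lemma}[Bracket dilation lemma]\label{bracket}
Let $a\in\R^D$ and $Z\in n^{-1}\Z^D$, and put $\varphi(y)=a\cdot\{yZ\}$, with fractional parts in $[0,1)^D$. Let $y,y'\in[n]$ and $\lambda\in[K]$ be independent and uniform. Suppose that
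\[
\Prob\big(\varphi(\lambda y)-\varphi(\lambda y')=\lambda(\varphi(y)-\varphi(y'))\big)\ge\rho
\]
and that $K\ge C(5^D/\rho)^3$, where $C$ is a large absolute constant. Then $\Prob(\varphi(y)=\varphi(y'))\gg\rho^2$.
\end{lemma}

\begin{proof}
Let $\vartheta=\max_t\Prob(\varphi(y)=t)$, and let $S$ be the set of values of $\varphi(y)-\varphi(y')$. The point $\{yZ\}$ is uniform on the $n'$ points of $\mathcal L=\Z Z+\Z^D$ in $[0,1)^D$. Each element of $S+S$ is $a\cdot x$ for some $x\in\mathcal L\cap(-2,2)^D$. Choose one such $x$ for each element, and add to it the $\vartheta n'$ points giving the most popular value of $\varphi$. The sums are distinct points of $\mathcal L\cap[-2,3)^D$, so
\[
|S|\le|S+S|\le5^D/\vartheta.
\]
Each value of $\varphi(y)-\varphi(y')$ has probability at most $\vartheta$. Hence at least $\rho K/\vartheta$ pairs $(\lambda,t)\in[K]\times S$ have $\lambda t\in S$. For such a pair and any $c\in S$, the point $(t,\lambda t+c)$ of $S\times(S+S)$ lies on the line with slope $\lambda$ and intercept $c$. By Lemma \ref{st},
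\[
\rho K|S|/\vartheta\ll(K|S|^2|S+S|)^{2/3}+|S||S+S|+K|S|.
\]
Thus $\rho\ll5^DK^{-1/3}+\vartheta$, and so $\vartheta\gg\rho$. The required probability is at least $\vartheta^2$.
\end{proof}

\section{Multilinear phases}
Let $Y=\prod_{i\in I}Y_i$, where $2\le|I|\le k$. All measures are finitely supported probability measures, and all measures on $Y$ are products.

\begin{definition}
A \emph{cylinder product} is a product of $1$-bounded functions on $Y$, each of which omits some variable. A function has \emph{lower order} if it equals $\sum_\nu a_\nu\Pi_\nu$, where the $\Pi_\nu$ are cylinder products and $\sum|a_\nu|\le V^{O(1)}$. For functions of modulus one, we write $\Phi\sim\Phi'$ if $\Phi\overline{\Phi'}$ has lower order.

We call $\Phi$ \emph{biased} for $\mu$ if $|\int\Phi\Pi\,d\mu|\ge V^{-O(1)}$ for some cylinder product $\Pi$. We call it \emph{null} on $\prod B_i$ if it is biased, uniformly, for every $\mu$ supported on $\prod B_i$.
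\end{definition}

The relation $\sim$ preserves bias. It respects products, conjugation, and the substitution for each variable of a function of its own block of new variables.

\begin{lemma}\label{fourier}
Let $D=O(d)$, and let $u_1,\dots,u_n\colon Y\to\R^D$ be $O(1)$ maps with short values, each omitting some variable. Suppose that the derivatives of $\phi\colon\R^D\to\mathbb C$ of orders up to $2D$ are at most $V^{O(1)}$ at short points. Then $\phi(u_1+\dots+u_n)$ has lower order.

In particular, $e(P(u_1,\dots,u_n))$ has lower order if $P$ is a real polynomial of degree $O(1)$ with short coefficients.
\end{lemma}

\begin{proof}
Multiply $\phi$ by a product of one-dimensional cutoffs at scale $R^{O(1)}$, and expand in a Fourier series on a cube. Integrating by parts at most twice in each coordinate bounds the coefficients by $V^{O(1)}\prod_i(1+\nu_i^2)^{-1}$, so their sum is at most $V^{O(1)}$. A character evaluated at $\sum u_j$ is a cylinder product. For the last claim, place the $u_j$ in separate coordinates. The derivatives of $e(P)$ of order $O(d)$ are at most $(dR)^{O(d)}=V^{O(1)}$.
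\end{proof}

For $y,y'\in Y$ and $\omega\in\{0,1\}^I$, let $y^\omega$ have $i$th coordinate $y_i$ if $\omega_i=0$ and $y_i'$ otherwise. Put $\square\beta=\sum_\omega(-1)^{|\omega|}\beta(y^\omega)$. Then $e(\beta)$ is biased for $\mu$ if and only if $\E_{y,y'\sim\mu}e(\square\beta)\ge V^{-O(1)}$. One direction is Cauchy--Schwarz in each variable, and the other follows by fixing $y'$.

Now let the $Y_i$ be abelian groups. We call $\Phi$ a \emph{multilinear phase} if for every $i$ we have $\Phi\sim e(\beta(z)(y_i))$, where $z$ denotes the other variables and $\beta(z)\in\mathrm{Hom}(Y_i,\R)$. In this notation,
\begin{equation}\label{criterion}
\Phi\text{ is biased for }\mu\iff\E_{z,z'}|\widehat{\mu_i}(\square\beta)|^2\ge V^{-O(1)},
\end{equation}
where $\square$ acts on $z$ and $\widehat{\mu_i}(\beta)=\int e(\beta)\,d\mu_i$.

\begin{lemma}\label{rules}
Let $\Phi$ and $\Phi'$ be multilinear phases. Boxes below lie in groups $\Z^n$ with $n=O(1)$.
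\begin{enumerate}
\item[(i)] Suppose that $\Phi$ is biased for $\mu$, and that $\mu_i$ is uniform on a box with $T_c$ points on its $c$th side. Then $\Phi$ stays biased when $\mu_i$ is replaced by any measure on a box with sides at most $V^{O(1)}T_c$.
\item[(ii)] If $\Phi$ and $\Phi'$ are null on a product of boxes, then so is $\Phi\Phi'$.
\item[(iii)] Let $Y_i=\Z$, let $a=O(1)$ be a nonzero integer, and let $T_1,\dots,T_n\ge K$. Suppose that $\Phi(z,at_1\cdots t_n)$ is biased when the $t_c$ are separate variables, uniform on $[T_c]$. Then $\Phi$ is biased for the same measure on $z$ and any measure on an interval of length $O(T_1\cdots T_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use \eqref{criterion} and sum the geometric series. With probability at least $V^{-O(1)}$, we have $\|\square\beta(e_c)\|\le V^{O(1)}/T_c$ for every coordinate vector $e_c$. Cut the new box into $V^{O(1)}$ pieces, on each of which all such characters vary by at most $1/10$. Some piece has mass at least $V^{-O(1)}$. By \eqref{criterion}, $\Phi$ is biased for the new measure conditioned on this piece. The indicator of the piece can be absorbed into the cylinder product.

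(ii) Translating one variable at a time shows that $\Phi'(\cdot+a)\sim\Phi'$, uniformly in $a$. Let $B$ be the product of boxes, and let $\Pi,\Pi'$ witness the bias for the uniform measure. We have
\[
\sum_a\sum_y(1_B\Phi\Pi)(y)\,(1_B\Phi'\Pi')(y+a)=\Big(\sum_B\Phi\Pi\Big)\Big(\sum_B\Phi'\Pi'\Big),
\]
and only $O(|B|)$ values of $a$ contribute. One of them shows that $\Phi\Phi'$ is biased for the uniform measure. Now apply (i) in each variable.

(iii) The hypothesis gives $\E\,e(a\,\square\beta(1)\prod_c(t_c-t_c'))\ge V^{-O(1)}$. Apply Lemma \ref{weyl} in $t$, and pigeonhole the resulting integer. We get a positive integer $q\le V^{O(1)}$ such that $\|q\,\square\beta(1)\|\le V^{O(1)}/(T_1\cdots T_n)$ with probability at least $V^{-O(1)}$. Finish as in (i), using progressions of difference $q$ as pieces.
\end{proof}

For $i\ne i'$ and $\lambda\in[K]$, define the commuting operators
\[
\partial^\lambda_{i,i'}\Phi=\Phi(\dots,\lambda y_i,\dots,y_{i'},\dots)\,\overline{\Phi(\dots,y_i,\dots,\lambda y_{i'},\dots)}.
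\]
On real-valued functions we take the corresponding difference. These operators respect $\sim$, uniformly in $\lambda$. For $I=[s]$, we let $\D$ be a product of $E$ such operators, $k^2$ for each pair $i<i'$. Each factor has its own \emph{multiplier} $\lambda\in[K]$. All statements about $\D$ are made for every choice of multipliers, with uniform constants.

\section{Phases attached to Lie algebras}
\begin{definition}
A \emph{system} over $I$ is a Lie lattice with an orthogonal decomposition $\h=\bigoplus_{\emptyset\ne A\subseteq I}\h_A$ into good subspaces, such that $\Lambda=\bigoplus(\Lambda\cap\h_A)$ and
\[
[\h_A,\h_B]\subseteq\h_{A\cup B},\qquad[\h_A,\h_B]=0\ \text{ if }A\cap B\ne\emptyset.
\]
It comes with a short linear functional $\xi$ on $\h_I$ which is integral on $\Lambda\cap\h_I$. We extend $\xi$ by zero on the other components.
\end{definition}

Round along the chain $\bigoplus_{|A|\ge t}\h_A$, always taking fractional parts componentwise. If this writes $x=b\gamma$, put $\chi(x)=e(\xi(\log b))$.

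A map $\sigma\colon Y\to\exp\h$ is \emph{local} if $(\log\sigma)_A$ depends only on $(y_i)_{i\in A}$. It is \emph{multi-additive} if this component is moreover additive in each of these variables. By BCH, both classes are closed under products and inverses. A \emph{lift} of $\sigma$ is a local map $b$ with short values and $b\in\sigma\exp\Lambda$. Rounding a local map produces a lift.

\begin{lemma}\label{calculus}
Let $\sigma$ be local.
\begin{enumerate}
\item[(i)] For every lift $b$ we have $\chi(\sigma)\sim e(\xi(\log b))$.
\item[(ii)] Fix $i$, and write $\sigma=\exp(X)\sigma_0$, where $X\in\bigoplus_{A\ni i}\h_A$ and $\log\sigma_0\in\bigoplus_{A\not\ni i}\h_A$. Let $b_0$ be a lift of $\sigma_0$ with logarithm in the second subalgebra, and put $Z=\Ad(b_0^{-1})X$. Then $b_0\exp\{Z\}$ is a lift of $\sigma$, and $\chi(\sigma)\sim e(\xi(Z))$. In particular, if $\sigma$ is multi-additive then $\chi(\sigma)$ is a multilinear phase.
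\item[(iii)] Suppose that $(\log\sigma)_A$ takes values in a good subspace $U_A\subseteq\h_A$, and that $\xi$ kills every Lie monomial in elements of the $U_A$. Then $\chi(\sigma)\sim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Two lifts have the form $b$ and $b\gamma$, where $\gamma$ is local, short and valued in $\exp\Lambda$. Since $\h_I$ is central, $\xi(\log b\gamma)-\xi(\log b)$ is an integer plus a polynomial in the components of $\log b$ and $\log\gamma$ with $A\ne I$. Apply Lemma \ref{fourier}.

(ii) The ideal $\bigoplus_{A\ni i}\h_A$ is abelian. So if $\sigma_0=b_0\gamma_0$, then
\[
\sigma=b_0\exp\{Z\}\,\exp(Z-\{Z\})\gamma_0.
\]
As in (i), $e(\xi(\log(b_0\exp\{Z\})))\sim e(\xi(\{Z\}))=e(\xi(Z))$. If $\sigma$ is multi-additive, then $X$ and $Z$ are additive in $y_i$.

(iii) The $U_A$ generate a subalgebra with good components, on which $\xi$ vanishes. Take a lift inside it and use (i).
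\end{proof}

We shall apply (iii) to direct sums of $O(1)$ systems, with a signed sum of their functionals. By (i), the phase of such a sum is equivalent to the corresponding product of phases and conjugates.

\begin{lemma}\label{partition}
Let $\log\sigma(t)=\sum_At_A\theta_A$, where $t\in\R^I$, $t_A=\prod_{i\in A}t_i$ and $\theta_A\in\h_A$. For a partition $\pi$ of $I$, put $\chi_\pi=\chi(\exp\sum_{A\in\pi}t_A\theta_A)$. Let $\D'$ be a product of $O(1)$ operators $\partial^\lambda_{i,i'}$ which includes one for each pair separated by a partition $\pi_0$. Then
\[
\D'\chi(\sigma)\sim\prod_{\pi\text{ refines }\pi_0}\D'\chi_\pi.
\]
\end{lemma}

\begin{proof}
Take one main copy of $\h$ with functional $\xi$, and one copy with functional $-\xi$ for each $\pi$. Let $U_A$ be $\h_A$, embedded diagonally in the main copy and the copies with $A\in\pi$. A monomial can reach the component $I$ only if its sets form a partition $\pi$. It then appears equally in the main copy and in copy $\pi$, and nowhere else. Lemma \ref{calculus}(iii) gives $\chi(\sigma)\sim\prod_\pi\chi_\pi$. Finally, $\partial^\lambda_{i,i'}\chi_\pi=1$ if $i$ and $i'$ lie in one block of $\pi$.
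\end{proof}

Now let $\g$ be a Lie lattice, and let $\xi$ be a short functional on $\g_{(s)}$ which is integral on lattice points. Take commuting symbols $\ep_1,\dots,\ep_s$ with $\ep_r^2=0$, and put $\ep_A=\prod_{r\in A}\ep_r$. Then
\begin{equation}\label{system}
\bigoplus_{\emptyset\ne A\subseteq[s]}\g_{(|A|)}\ep_A
\end{equation}
is a system. It defines a multilinear phase on $\g^s$,
\[
\chi_\xi(x_1,\dots,x_s)=\chi\big(\exp(x_1\ep_1+\dots+x_s\ep_s)\big).
\]
We record two consequences of Lemma \ref{calculus}(iii). First, regarding $(x,x')$ as one variable,
\begin{equation}\label{additive}
\chi_\xi(\dots,x+x',\dots)\sim\chi_\xi(\dots,x,\dots)\,\chi_\xi(\dots,x',\dots).
\end{equation}
For this use three copies of \eqref{system}, with the subspace $\{(x+x',x,x')\}$ in the given position and the diagonal in the others. Second, $\chi_\xi\sim1$ when one argument is restricted to $[\g,\g]$. So up to $\sim$, each argument matters only modulo $[\g,\g]$.

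\begin{lemma}[Integrality]\label{integral}
For each $r\in[s]$ we have $\D\chi_\xi\sim e(\eta_r(z)(x_r))$, where $z$ denotes the other arguments. Here $\eta_r(z)$ is a linear functional on $\g$ of norm at most $K^ER^{O(1)}$, which kills $[\g,\g]$ and is integral on $\Lambda$.
\end{lemma}

\begin{proof}
Let $A\supsetneq\{r\}$, and let $v\in\g_{(|A|)}\ep_A$ be a multilinear function of $(x_i)_{i\in A}$. For any local map $u$, only components of $\log u$ disjoint from $A$ contribute to $\xi(\Ad(u)v)$. This function is therefore linear in each $x_i$ with $i\in A$, and $\D$ kills it.

Apply Lemma \ref{calculus}(ii) with $i=r$, and write $\sigma_0=b_0\gamma_0$. Both $X$ and $\Ad(\sigma_0^{-1})X$ equal $x_r\ep_r$ plus a sum of terms like $v$. Since $Z=\Ad(b_0^{-1})X=\Ad(\gamma_0)\Ad(\sigma_0^{-1})X$, we get
\[
\D\,\xi(Z)=\D\,\xi\big(\Ad(b_0^{-1})x_r\ep_r\big)=\D\,\xi\big(\Ad(\gamma_0)x_r\ep_r\big).
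\]
The middle expression is linear in $x_r$ and has the stated norm. It vanishes for $x_r\in[\g,\g]$, because $\g_{(s+1)}=0$. The last expression is an integer for $x_r\in\Lambda$.
\end{proof}

\section{The induction on the degree}
A \emph{smooth nilsequence of degree $\kappa\le k$} consists of the following data.
\begin{itemize}
\item A Lie lattice $\g$ with a filtration $\g=\g_0=\g_1\supseteq\dots\supseteq\g_{\kappa+1}=0$ by good subspaces, such that $2\dim\g\cdot\prod_{i=1}^\kappa(2^i+1)\le m_0$.
\item A polynomial $p(n)=\sum_j\alpha_jn^j$ on $\Z^\ell$ with $\alpha_j\in\g_{|j|}$.
\item A function $F$ on $\exp\g/\exp\Lambda$ with $\|F\|_{C^{m_0}}\le V^{O(1)}$ and frequency $\xi$ on $\g_{(s)}$. We allow $\xi$ or $\g_{(s)}$ to be zero.
\end{itemize}
The dimension condition holds if $\dim\g=d$. We put $f(n)=F(\exp p(n))$.

Suppose that $\|F\|_\infty\ge V^{-O(1)}$. Then any frequency of $F$ on a central subspace is integral on lattice points. It is also short, as one sees by differentiating $m_0$ times. In particular $\chi_\xi$ is defined.

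\begin{proposition}\label{induction}
Let $\min_iN_i\ge K^{kE+1}$, and put $L_j=\lfloor N^j/K^{kE}\rfloor$. Suppose that a smooth nilsequence satisfies
\begin{equation}\label{hyp}
\Big|\sum_{n\in\Omega}f(n)\Big|\ge V^{-O(1)}|[N]|
\end{equation}
for some box $\Omega\subseteq[N]$. Then for every tuple $J=(j_1,\dots,j_s)$ of nonzero multi-indices, the phase
\[
\Psi_J(y)=\D\chi_\xi(y_1\alpha_{j_1},\dots,y_s\alpha_{j_s})
\]
is null on the integer box $\prod_r[-L_{j_r},L_{j_r}]$.
\end{proposition}

\begin{proof}
Put $|J|=\sum_r|j_r|$. If $|J|>\kappa$, then $\Psi_J\sim1$ by Lemma \ref{calculus}(iii) with $U_{\{r\}}=\g_{|j_r|}\ep_r$. This settles $\kappa<s$. We induct on $\kappa$, and assume $\kappa\ge s$.

\medskip\noindent\textbf{Step 1: Preliminary reductions.}
Expand $F=\sum_\zeta F_\zeta$ in characters of the central torus $\g_\kappa/(\Lambda\cap\g_\kappa)$. Each $F_\zeta$ retains the frequency $\xi$ and the $C^{m_0}$ bound. Let $z_i$ be a short basis of $\Lambda\cap\g_\kappa$, and put $w(\zeta)=\prod_i(1+\zeta(z_i)^2)$. Then
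\[
\|F_\zeta\|_\infty\le V^{O(1)}/w(\zeta),\qquad\sum_\zeta w(\zeta)^{-2/3}\le V^{O(1)}.
\]
So some $F_\zeta$ contributes at least $V^{-O(1)}w(\zeta)^{-2/3}|[N]|$ to \eqref{hyp}. Comparison with the first bound gives $w(\zeta)\le V^{O(1)}$. We may therefore assume that $F$ has a frequency $\zeta$ on $\g_\kappa$. It is short, and it agrees with $\xi$ on $\g_\kappa\cap\g_{(s)}$.

For $a\in\Z^\ell$, round $\exp p(a)=b_a\gamma_a$, and define $p_a(n)=\sum_{j\ne0}\alpha_j^an^j$ by
\[
\exp p(a+n)=b_a\exp(p_a(n))\gamma_a.
\]
Then $f(a+n)=F(b_a\exp p_a(n))$. Also $\|F(b_a\,\cdot)\|_{C^{m_0}}\le V^{O(1)}$, since $\Ad(b_a)$ is short. We have
\begin{equation}\label{shift}
\alpha^a_j\equiv\alpha_j\pmod{\g_{|j|+1}},\qquad
\alpha^a_j\equiv\sum_{i\ge j}\binom ija^{i-j}\alpha_i\pmod{[\g,\g]}.
\end{equation}
The second congruence is Taylor's formula. For the first, consider the Lie algebra of polynomials with $j$th coefficient in $\g_{|j|}$. Those with $j$th coefficient in $\g_{|j|+1}$ form an ideal, which contains the constants and $p(a+\cdot)-p$.

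\medskip\noindent\textbf{Step 2: A null phase of top degree.}
Let $I=[\kappa]$. Let the $h_i$, $i\in I$, be independent and uniform on the box with sides $\lfloor N_c/V^C\rfloor$, where $C=O(1)$ is large. Translating $\Omega$ by $\sum h_i$ has a negligible effect on \eqref{hyp}. So for some $a$,
\begin{equation}\label{cube}
|\E_hf(a+h_1+\dots+h_\kappa)|\ge V^{-O(1)}.
\end{equation}

Take commuting symbols $\iota_i$ with $\iota_i^2=\iota_i$, and form the Lie lattice $\mathfrak k=\bigoplus_{\emptyset\ne A\subseteq I}\g_{|A|}\iota_A$. Its quotient
\[
\h=\bigoplus_A(\g_{|A|}/\g_{|A|+1})\,\iota_A
\]
is a system over $I$ with functional $\zeta$. The $A$-component of $p_a(\sum_ih_i\iota_i)\in\mathfrak k$ consists of the monomials involving exactly the $h_i$ with $i\in A$. Only those of degree $|A|$ survive in $\h$. Hence the image $\sigma$ of $\exp p_a(\sum h_i\iota_i)$ in $\exp\h$ is multi-additive.

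Round $\exp p_a(\sum h_i\iota_i)$ in $\mathfrak k$, componentwise, along the chain $\bigoplus_A\g_{\max(t,|A|)}\iota_A$. This gives $\exp\sum_Au_A\iota_A$, where $u_A$ is short and depends only on $(h_i)_{i\in A}$. Its image in $\exp\h$ is a lift of $\sigma$. Setting every $\iota_i=1$ is a homomorphism $\mathfrak k\to\g$ which respects the lattices, so
\[
f(a+h_1+\dots+h_\kappa)=e(\zeta(u_I))\,F\Big(b_a\exp\sum_{A\ne I}u_A\Big).
\]
The last factor has lower order, by Lemma \ref{fourier} with $\phi(X)=F(b_a\exp X)$. To check its hypothesis, write each coordinate derivative in $X$ as a combination of right-invariant fields. The coefficients are polynomials of degree at most $k$ with short coefficients, so $2\dim\g\le m_0$ differentiations cost $(dR)^{O(d)}$.

Thus \eqref{cube} shows that $\chi(\sigma)$ is biased. By Lemma \ref{rules}(i), it is null on $[N]^I$.

\medskip\noindent\textbf{Step 3: The case $|J|=\kappa$.}
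Choose a partition $\pi_0=\{A_1,\dots,A_s\}$ of $I$ and a map $c\colon I\to[\ell]$ with $\sum_{i\in A_r}e_{c(i)}=j_r$. Restrict to $h_i=t_ie_{c(i)}$. Then $\log\sigma=\sum_At_A\theta_A$, and by \eqref{shift}, $\theta_{A_r}$ is the class of $j_r!\,\alpha_{j_r}\iota_{A_r}$.

Form $\D'$ from $\D$ by replacing each $\partial^\lambda_{r,r'}$ by some $\partial^\lambda_{i,i'}$ with $i\in A_r$ and $i'\in A_{r'}$. Since $|A_r||A_{r'}|\le k^2$, we can arrange that every such pair occurs. Put $T_i=\lfloor N_{c(i)}/K^E\rfloor\ge K$. The function $\D'\chi(\sigma)$ is a product of $2^E$ dilates of $\chi(\sigma)$ and its conjugate. Each is null on $\prod[T_i]$ by Step 2, and so is their product by Lemma \ref{rules}(ii).

A proper refinement $\pi$ of $\pi_0$ has more than $s$ blocks. As $\h$ has step at most $s$, Lemma \ref{calculus}(iii) gives $\chi_\pi\sim1$. The same lemma gives
\[
\chi_{\pi_0}\sim\chi_\xi(j_1!\,t_{A_1}\alpha_{j_1},\dots,j_s!\,t_{A_s}\alpha_{j_s}).
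\]
To see this, regard \eqref{system} as a system over $I$, with $\ep_r$ in component $A_r$. In its direct sum with $\h$, take $U_{A_r}$ to be the diagonal image of $\g_{|A_r|}$. The relevant monomials come from $\g_\kappa\cap\g_{(s)}$, where $\zeta=\xi$.

By Lemma \ref{partition}, the function $\Psi_J(j_1!\,t_{A_1},\dots,j_s!\,t_{A_s})$ is null on $\prod[T_i]$. Since $\prod_{i\in A_r}T_i\gg L_{j_r}$, we finish by applying Lemma \ref{rules}(iii) to each block in turn.

\medskip\noindent\textbf{Step 4: The case $|J|<\kappa$.}
Put $q=2^\kappa$. For $a_0,\dots,a_q\in\Z^\ell$, consider
\[
\sum_{n\in[N]}(1_\Omega f)(2n+a_0)\prod_{i=1}^q\overline{(1_\Omega f)(n+a_i)}.
\]
The sum of this over all $a_0,\dots,a_q$ has modulus $|[N]|\,|\sum_\Omega f|^{q+1}$. Only shifts whose $c$th coordinates are $O(N_c)$ contribute. For some such shifts, the function $f'(n)=f(2n+a_0)\prod_i\overline{f(n+a_i)}$ therefore satisfies \eqref{hyp} on a box in $[N]$.

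We claim that $f'$ is a smooth nilsequence of degree $\kappa-1$. For $t\ge1$, put
\[
\g'_t=\{(x_0,\dots,x_q)\in\g_t^{q+1}:\ x_0\equiv2^tx_1,\ x_1\equiv\dots\equiv x_q\pmod{\g_{t+1}}\}.
\]
These subspaces are good, and they form a filtration of $\g'=\g'_1$. By \eqref{shift}, the $j$th coefficient of $(p_{a_0}(2n),p_{a_1}(n),\dots,p_{a_q}(n))$ lies in $\g'_{|j|}$. The function
\[
F(b_{a_0}x_0)\prod_{i=1}^q\overline{F(b_{a_i}x_i)}
\]
on $\exp\g'$ has $C^{m_0}$ norm $V^{O(1)}$. It is invariant under $\g'_\kappa=\{(qz,z,\dots,z):z\in\g_\kappa\}$. So it descends to $\g'/\g'_\kappa$, which has dimension at most $(q+1)\dim\g$. Its frequency $\xi'$ there is induced by $\xi(x_0)-\sum_{i\ge1}\xi(x_i)$ on $\g'_{(s)}$. This proves the claim.

Compare $\chi_{\xi'}$ with $q+1$ copies of $\chi_\xi$ by Lemma \ref{calculus}(iii), using the subspace $\{(x\bmod\g'_\kappa,x_0,\dots,x_q):x\in\g'\}$ in each position. The induction hypothesis then says that
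\[
\D\chi_\xi\big((2^{|j_r|}y_r\alpha^{a_0}_{j_r})_r\big)\prod_{i=1}^q\overline{\D\chi_\xi\big((y_r\alpha^{a_i}_{j_r})_r\big)}
\]
is null on $\prod_r[-L_{j_r},L_{j_r}]$. Expand this using \eqref{additive} and the second congruence in \eqref{shift}. Up to $\sim$ we obtain
\begin{equation}\label{leading}
\Psi_J\big((2^{|J|}-2^\kappa)y_1,y_2,\dots,y_s\big)
\end{equation}
times $O(1)$ factors $\Psi_{J'}(c_1y_1,\dots,c_sy_s)^{\pm1}$. Here $j'_r\ge j_r$, $|J'|>|J|$, and the $c_r$ are integers of size $O(N^{j'_r-j_r})$, so that $|c_ry_r|\ll L_{j'_r}$. These factors are null, by downward induction on $|J|$ and Lemma \ref{rules}(i). By Lemma \ref{rules}(ii), so is \eqref{leading}. As $2^{|J|}\ne2^\kappa$, Lemma \ref{rules}(iii) with $n=1$ shows that $\Psi_J$ is null.
\end{proof}

\section{The equidistribution theorem}
\subsection{Spreading the bias to a subspace}
Keep the hypotheses of Proposition \ref{induction}. Let $\mathcal E$ be the set of linear functionals $\eta$ on $\g$ which kill $[\g,\g]$, are integral on $\Lambda$, have norm at most $K^{kE+1}$, and satisfy
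\[
\|\eta(\alpha_j)\|\le K^{kE+1}/N^j\qquad\text{for all }j\ne0.
\]
Let $W$ be their common kernel.

\begin{proposition}\label{spread}
The phase $\D\chi_\xi$ is null on $W^s$.
\end{proposition}

\begin{proof}
Let $\mu$ be the law of $\sum_{1\le|j|\le k}y_j\alpha_j$, with the $y_j\in[L_j]$ independent and uniform. Substitute such a sum for each argument. By \eqref{additive}, $\D\chi_\xi$ becomes equivalent to a product of the phases $\Psi_J$. By Proposition \ref{induction} and Lemma \ref{rules}(ii), it is biased for $\mu^s$.

We replace the factors of $\mu^s$ by arbitrary measures on $W$, one at a time. At the $r$th stage, Lemma \ref{integral} and \eqref{criterion} show that $|\widehat\mu(\square\eta_r)|\ge V^{-O(1)}$ with probability at least $V^{-O(1)}$. On this event $\|\square\eta_r(\alpha_j)\|\le V^{O(1)}/L_j$ for all $j\ne0$, so $\square\eta_r\in\mathcal E$. Then $\widehat\nu(\square\eta_r)=1$ for every measure $\nu$ on $W$, and \eqref{criterion} allows the replacement.
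\end{proof}

\subsection{From bias to vanishing}
\begin{proposition}\label{vanish}
We have $\xi([[w_s,w_{s-1}],\dots,w_1])=0$ for all $w_1,\dots,w_s\in W$.
\end{proposition}

\begin{proof}
The space $W$ is spanned by lattice vectors. By multilinearity we may assume that $w_r\in P^{-1}\Lambda$ and $|w_r|\le K^{-E-1}$, for some integer $P\ge K$. No estimate below depends on $P$.

Work in the system \eqref{system}. For integers $y_r$, put
\[
\tau_t=\exp(y_tw_t\ep_t)\cdots\exp(y_1w_1\ep_1),\qquad z_s=w_s\ep_s,\qquad z_{t-1}=[z_t,w_{t-1}\ep_{t-1}],
\]
with $\tau_0=1$. Given a lift $b$ of $\tau_{t-1}$ involving only $\ep_1,\dots,\ep_{t-1}$, define
\[
\psi_t(y_1,\dots,y_{t-1})=\xi(\Ad(b^{-1})z_t),\qquad\Theta_t(y_1,\dots,y_{t-1},u)=e(u\psi_t)\quad(u\in\R).
\]
We must show that the constant $\psi_1$ is zero.

For $t\ge2$, the components $A$ which contain $\{t,\dots,s\}$ or are disjoint from it form a system over $[t]$. In it, $\Theta_t\sim\chi(\exp(uz_t)\tau_{t-1})$ by Lemma \ref{calculus}(ii). Hence $\Theta_t$ is a multilinear phase, and up to $\sim$ it does not depend on the lift.

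Let $\D_t$ be the product of the factors $\partial^\lambda_{r,r'}$ of $\D$ with $r,r'\le t$. Consider the statement
\begin{equation}\tag{$*_t$}
\D_t\Theta_t\text{ is null on }[P^s]^{t-1}\times\R\text{ for every choice of multipliers.}
\end{equation}
Lemma \ref{partition}, for the partition into singletons, gives $\D\Theta_s\sim\D\chi_\xi(y_1w_1,\dots,uw_s)$. So $(*_s)$ follows from Proposition \ref{spread}.

We use the following criterion, for a real function $\Psi$ and a measure $\mu$ on its domain:
\begin{equation}\label{real}
e(u\Psi)\text{ is biased for }\mu\times\nu\text{ for every }\nu\text{ on }\R\iff\Prob(\square\Psi=0)\ge V^{-O(1)}.
\end{equation}
This follows from \eqref{criterion}. For the forward direction, let $\nu$ be the convolution of the uniform measures on $\{0,1/(2\beta)\}$, over the finitely many nonzero values $\beta$ of $\square\Psi$. Now assume $(*_t)$ for some $t\ge2$.

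\medskip\noindent\textbf{Step 1: Removing the operators that involve $u$.}
Let $r<t$, and let $\D'$ be a product of some factors of $\D_t$, with fixed multipliers. Suppose that $\partial^\lambda_{r,t}\D'\Theta_t$ is null on $[P^s]^{t-1}\times\R$ for every $\lambda\in[K]$. We show that $\D'\Theta_t$ is null there too.

Choose the lift of $\tau_{t-1}$ given by Lemma \ref{calculus}(ii) with $i=r$. If $\tau_{t-1}|_{y_r=0}=b_0\gamma_0$, this lift is
\[
b=b_0\exp\{y_rZ\},\qquad Z=\Ad(\gamma_0\tau_{r-1}^{-1})w_r\ep_r.
\]
Here $Z$ does not depend on $y_r$, and $P^sZ$ is a lattice vector. For this lift,
\[
\psi_t=-\xi\big([\{y_rZ\},\Ad(b_0^{-1})z_t]\big).
\]
Write $\D'\Theta_t=e(u\Psi)$. Then $\Psi$ is a linear combination of $O(1)$ integer dilates of $\psi_t$. Fix $y_i,y_i'$ for $i\ne r$, and let $\varphi(y_r)$ be the result of applying $\square$ to $\Psi$ in those variables. In lattice coordinates, $\varphi$ has the form required by Lemma \ref{bracket}, with $n=P^s$ and $D=O(d)$.

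By \eqref{real}, for each $\lambda$ the equation
\[
\varphi(\lambda y_r)-\varphi(\lambda y_r')=\lambda(\varphi(y_r)-\varphi(y_r'))
\]
holds with probability at least $V^{-O(1)}$ over uniform $y,y'\in[P^s]^{t-1}$. Average over $\lambda\in[K]$. For a proportion at least $V^{-O(1)}$ of the fixed variables, Lemma \ref{bracket} applies with $\rho=V^{-O(1)}$. Hence $\Prob(\square\Psi=0)\ge V^{-O(1)}$. By \eqref{real} and Lemma \ref{rules}(i), $\D'\Theta_t$ is null.

After at most $E$ repetitions, $\D_{t-1}\Theta_t$ is null on $[P^s]^{t-1}\times\R$ for every choice of the remaining multipliers.

\medskip\noindent\textbf{Step 2: Taking one more commutator.}
For $|y_{t-1}|\le K^{E+1}$, we may use the lift $\exp(y_{t-1}w_{t-1}\ep_{t-1})b'$, where $b'$ is a lift of $\tau_{t-2}$. It gives $\psi_t=y_{t-1}\psi_{t-1}$, since terms without $\ep_{t-1}$ are killed by $\xi$. Write $\D_{t-1}(u\psi_{t-1})=u\Psi(y_1,\dots,y_{t-2})$. On the range $y_{t-1}\in[K]$ we then have
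\[
\D_{t-1}\Theta_t\sim e(uy_{t-1}\Psi).
\]
Take $y_{t-1}$ uniform on $[K]$ and the earlier variables uniform on $[P^s]$. By Step 1 and \eqref{real},
\[
\Prob\big((y_{t-1}-y_{t-1}')\,\square\Psi=0\big)\ge V^{-O(1)}.
\]
The event $y_{t-1}=y'_{t-1}$ has probability only $1/K$, so $\Prob(\square\Psi=0)\ge V^{-O(1)}$. If $t\ge3$, then \eqref{real} and Lemma \ref{rules}(i) give $(*_{t-1})$. If $t=2$, then $\square\Psi$ is the constant $\psi_1$, which must therefore vanish.
\end{proof}

\subsection{Finishing the proof}
\begin{proof}[Proof of Theorems \ref{main} and \ref{smooth}]
If $s=1$, then $F=F(0)e(\xi)$ with $|F(0)|\ge\delta$. Thus $\xi$ has size at most $1/\delta$, and Lemma \ref{weyl} gives the result.

Let $s\ge2$, and put $m=1$ in the Lipschitz case. Lemmas \ref{lattice}, \ref{norm} and \ref{smoothing} provide a smooth nilsequence with the same $\g$, $g$ and $\xi$, with mean at least $\delta/2\ge V^{-O(1)}$, and with
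\[
V\le d^{O(d)}\delta^{-O(1+d/m)}.
\]
Either $\min N_i<K^{kE+1}$, or Proposition \ref{vanish} applies. In the second case, take a maximal linearly independent subset of $\mathcal E$. Multiply its members by $c^2$, with $c$ as in Lemma \ref{lattice}. This gives horizontal characters of $G/\Gamma$ with common kernel $\exp W$. Their sizes, and their smoothness norms along $g$, are at most $K^{kE+2}$.

In step $s$, the logarithm of an $s$-fold group commutator is the corresponding Lie bracket. So \eqref{drop} holds, and $r\ge1$ because $\xi\ne0$. Finally $K^{kE+2}\le Q$ when $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{periodic}]
We argue as in \cite[Section 6]{Len1}, where the idea is credited to Candela and Sisask. The hypothesis holds on $[TN]$ for every positive integer $T$. There are only finitely many characters of size at most $Q$, so one family works for infinitely many $T$. The bounds $\|\eta_i\circ g\|_{C^\infty[TN]}\le Q$ then force $\|\eta_i\circ g\|_{C^\infty[N]}=0$.
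\end{proof}

\section{Optimality}
We store the position along the orbit in the centers of many Heisenberg groups. A Lipschitz function can read this information, but a horizontal character cannot.

\begin{proof}[Proof of Theorem \ref{sharp}]
Constants here depend on $s$. Let $G^*$ be the free $s$-step nilpotent Lie group on $Y_1,Y_2$, with the lattice $\Gamma^*$ generated by $\exp Y_1$ and $\exp Y_2$. Fix a nonzero vertical frequency $\xi$. By a partition of unity, there are $O(1)$ smooth vertical characters $F_a$ with frequency $\xi$ and $\sum_a|F_a|^2=1$.

Let $H$ be the Heisenberg group, and let $G=H^D\times G^*\times\R^{d'}$, with $0\le d'\le2$ and $D$ chosen so that $\dim G=d$. Use the product lattice, the product basis and the lower central series. Since $s\ge3$, we have $G_{(s)}=G^*_{(s)}$.

Given $b\in\Z^D$, let $x(t)\in H^D$ be the central element with coordinates $b_it$. Given a positive integer $L$ and a prime $N>L^2$, put
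\[
\gamma=\exp(Y_1)\exp(LY_2),\qquad g(n)=(x(n/N),\gamma^{n/N},0).
\]
Then $g(n)\Gamma$ is periodic modulo $N$. A horizontal character with values $u,v$ on $Y_1,Y_2$ satisfies $\eta(g(n))=(u+Lv)n/N$. If $|\eta|<L$ and $\|\eta\circ g\|_{C^\infty[N]}=0$, then $u=v=0$ and $G^*\subseteq\ker\eta$. So \eqref{drop} requires a character of size at least $L$.

Suppose that bounded functions $\phi_a$ on the nilmanifold of $H^D$ satisfy
\begin{equation}\label{interpolate}
\phi_a(x(n/N))=\overline{F_a(\gamma^{n/N})}\qquad\text{for all }n.
\end{equation}
Then $F=\delta\sum_a\phi_a\otimes F_a$ has frequency $\xi$, and $F(g(n)\Gamma)=\delta$ for all $n$. If the prescribed values are $O(\delta^{-1/2})$-Lipschitz, then they extend to bounded functions $\phi_a$ with the same property, and $F$ is $1$-Lipschitz for small $\delta$.

(i) Put $\theta=\delta^{1/2}$ and $T=(\sqrt D/\theta)^{D/2}$. Choose a prime $N\in[T,2T]$, and let $L=\lfloor\sqrt N\rfloor$. For uniform $b\in[N]^D$ and $N\nmid n$, comparison with the volume of a ball of radius $2\theta$ gives
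\[
\Prob\Big(\sum_i\|b_in/N\|^2\le\theta^2\Big)\le O(\theta/\sqrt D)^D<1/N.
\]
So for some $b$, the $N$ points $x(n/N)$ are separated by $\gg\theta$ in the Riemannian metric. The values in \eqref{interpolate} are then $O(1/\theta)$-Lipschitz, and $L>(d/\delta)^{cd}$.

(ii) Put $B=\lfloor\delta^{-1/2}\rfloor$, $b_i=B^{i-1}$ and $L=\lfloor B^{(D-1)/s}\rfloor>\delta^{-cd}$. In either metric, the distance between $x(t')$ and $x(t'+t)$ on the nilmanifold is
\[
\gg\max_i\|b_it\|\ge\min\big(1/(2B),\,B^{D-1}\|t\|\big).
\]
As $|\log\gamma|_2\ll L^s$, the prescribed values at these points differ by $O(\min(1,L^s\|t\|))$. They are therefore $O(B)$-Lipschitz, for every $N>L^2$.

(iii) Use the construction in (i) with $\theta=\delta^{1/(2m)}$. Solve \eqref{interpolate} with disjoint smooth bumps of radius comparable to $\theta$. The derivatives of $F$ of order at most $m$ are $O_{d,m}(\delta\theta^{-m})\le1$, and $L>\delta^{-cd/m}$.
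\end{proof}

\appendix
\section{Auxiliary lemmas}
Let $G/\Gamma$ be as in Theorem \ref{main}, with $s\ge2$. No constant below depends on its complexity.

\begin{lemma}\label{lattice}
Let $\mathcal L=\bigoplus\Z X_i$. There is a positive integer $c=O(1)$ such that $\log\Gamma\subseteq c^{-1}\mathcal L$, and such that $\Lambda=c\mathcal L$ satisfies $[\Lambda,\Lambda]\subseteq c_0\Lambda$ and $\exp\Lambda\subseteq\Gamma$.
\end{lemma}

\begin{proof}
The logarithm of an iterated group commutator is the corresponding Lie monomial plus longer monomials. By downward induction on length, each monomial of length at least two in the $X_i$ is a combination of logarithms of commutators of the corresponding $\exp X_i$, with denominators $O(1)$.

Suppose that $\log(\Gamma\cap G_{j+1})$ has denominators $O(1)$ with respect to $\mathcal L$. Then so do all monomials in the $X_i\in\g_j$, and by BCH so does $\log(\Gamma\cap G_j)$. By downward induction on $j$, both $\log\Gamma$ and $[\mathcal L,\mathcal L]$ have denominators $O(1)$.

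Next suppose that $\exp(c'\mathcal L\cap\g_{j+1})\subseteq\Gamma$. Let $x=\sum t_iX_i\in\g_j$, where the $t_i$ are multiples of a suitable integer $O_{c'}(1)$. By BCH, the logarithm of $\exp(-x)\prod\exp(t_iX_i)$ lies in $c'\mathcal L\cap\g_{j+1}$, so $\exp x\in\Gamma$. Induct downwards again, and take $c$ sufficiently divisible.
\end{proof}

Let $\mathcal B_j$ be the convex hull of the Lie monomials of length at least $j$ in vectors with $|X|_2\le1$. Then $[\mathcal B_i,\mathcal B_j]\subseteq\mathcal B_{i+j}$ and $\mathcal B_{k+1}=\{0\}$. The second part of the next lemma is a form of the usual ball-box estimate.

\begin{lemma}\label{norm}
There is a Euclidean norm $|\cdot|$ on $\g$ with unit ball inside $\mathcal B_1$, such that $|X|\le\sqrt d\,|X|_2$ and $|[X,Y]|\le\sqrt d\,|X||Y|$. If $|X|\le1$, then $\exp X$ is within $d^{O(1)}|X|^{1/k}$ of the identity in the original Riemannian metric.
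\end{lemma}

\begin{proof}
The norm $|\cdot|_*$ with unit ball $\mathcal B_1$ satisfies $|X|_*\le|X|_2$ and $|[X,Y]|_*\le|X|_*|Y|_*$. John's theorem gives a Euclidean norm with $|X|_*\le|X|\le\sqrt d\,|X|_*$.

We show by downward induction on $j$ that if $X\in\theta\mathcal B_j$ and $\theta\le1$, then $\exp X$ is within $d^{O(1)}\theta^{1/k}$ of the identity. By Carath\'eodory's theorem, $X$ is a sum of at most $d+1$ monomials. Each has some length $r$ with $j\le r\le k$, and entries of $|\cdot|_2$-norm at most $\theta^{1/r}$. The corresponding group commutator is within $O(\theta^{1/k})$ of the identity. Its logarithm differs from the monomial by an element of $O(\theta)\mathcal B_{j+1}$.

By BCH, $\exp X$ is the product of these commutators and of $\exp X'$, where $X'\in d^{O(1)}\theta\mathcal B_{j+1}$. Write $\exp X'=\exp(X'/n)^n$ with $n=d^{O(1)}$, and apply the induction hypothesis.
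\end{proof}

With this lattice and norm, $\g$ is a Lie lattice and every $\g_j$ is good, for any $R\ge d$. The $C^m$ norms below refer to the new norm.

\begin{lemma}\label{smoothing}
Let $F$ be $m$-smooth, or $1$-Lipschitz with $m=1$, and let it have frequency $\xi$. There is $R\ge d$ with
\[
\delta^{-1}\le V=R^d\le d^{O(d)}\delta^{-O(1+d/m)},
\]
and there is a function $F_1$ on $G/\Gamma$ with frequency $\xi$, such that $\|F-F_1\|_\infty\le\delta/2$ and $\|F_1\|_{C^{m_0}}\le V^{O(1)}$.
\end{lemma}

\begin{proof}
Put $n=1$ if $m<k$, and $n=\min(\lfloor m/k\rfloor,d)$ otherwise. Let $R=(d\delta^{-1/n})^{C}$, with $C=O(1)$ large. In orthonormal coordinates, let $\phi$ be a product of one-dimensional probability densities, each a convolution of $m_0$ standard bumps of width $1/(m_0dR)$. Then $\phi$ is supported on $|X|\le1/R$, and its derivatives of order at most $m_0$ have $L^1$ norm $V^{O(1)}$. Define
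\[
SF(x)=\int\phi(X)F(\exp(X)x)\,dX,\qquad F_1=F-(1-S)^nF.
\]
The operator $S$ preserves the frequency. We have $F_1=SF_2$ with $\|F_2\|_\infty\le2^n$. Since $dX$ is Haar measure, derivatives of $SF_2$ can be moved onto $\phi$. There they act as vector fields with polynomial coefficients of degree at most $k$ and size $d^{O(1)}$. Hence $\|F_1\|_{C^{m_0}}\le V^{O(1)}$.

If $m<k$, then $F$ has Lipschitz constant at most $\sqrt d$, and Lemma \ref{norm} gives $\|F-F_1\|_\infty\le d^{O(1)}R^{-1/k}\le\delta/2$.

If $m\ge k$, expand the monomials defining $\mathcal B_1$ into products of at most $k$ basis fields. This gives $\|F\|_{C^n}\le d^{O(n)}$. Up to sign, $(1-S)^nF(x)$ is an average of
\[
\partial_{t_1}\cdots\partial_{t_n}F(\exp(t_1Y_1)\cdots\exp(t_nY_n)x),\qquad t\in[0,1]^n,\quad|Y_i|\le1/R.
\]
This is an $n$th derivative of $F$ along conjugates of the $Y_i$, each of norm at most $e^{n\sqrt d/R}/R\le3/R$. So $\|F-F_1\|_\infty\le(d^{O(1)}/R)^n\le\delta/2$.
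\end{proof}

\end{document}
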